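\documentclass{amsart}
\usepackage{amssymb, enumerate, fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\term}[1]{{\bfseries\itshape #1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\interior}{int}

\begin{document}

\title{From quadratic maps to strange attractors of full rank}
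\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $k \geq 2$, we prove that the quadratic recurrence
$x_{n+k} = a + x_n^2 + b x_{n+k-1}$ has a strange attractor with $k$ positive Lyapunov
exponents and an absolutely continuous invariant measure for an open set of parameters
$(a,b)$. For $k=2$ this is Tatjer's family of limit return maps, and the result answers
the question of whether two-dimensional strange attractors persist in that family. The
proof iterates a singular limit that doubles the number of parameters. It shows that
rescaled iterates of the family approximate every composition of diffeomorphisms and folds
of $\R^k$.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The subject of this paper is the amplification of weak coupling. Take $k$ copies of a
quadratic map and let each one feel its neighbor very slightly. A coordinate that passes
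through the critical point almost forgets its position, and the small push it then
receives from its neighbor decides its future. A long stay near a repelling fixed point
magnifies the push into a phase displacement of order one. We prove that in a family with
only two parameters, this effect creates attractors that expand in all $k$ directions and
survive on open parameter sets.

The method has a parallel in the study of kicked oscillators. Wang and Young~\cite{WY03}, and Ott
and Stenlund~\cite{OS} for general limit cycles, split a return map into a kick and a
relaxation and send the relaxation time to infinity. In the resulting singular limit a weak
kick appears with a large amplitude, and a phase accumulated during the relaxation survives
as a free parameter. We use analogous phases to enlarge the family. Our singular limit is a
recurrence of the same type as the original one with twice as many coefficients, so the
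construction can be repeated indefinitely.

Nonhyperbolic attractors with one direction of instability are well understood.
Jakobson~\cite{J} found absolutely continuous invariant measures for a positive measure set
of quadratic maps of the interval. Benedicks and Carleson~\cite{BC} treated the H\'enon
family, Mora and Viana~\cite{MV} treated homoclinic bifurcations on surfaces, and Wang and
Young~\cite{WY08} developed a general theory of rank one attractors. These arguments control
the recurrence of a finite or very thin critical set.

With several directions of instability, the critical set is a hypersurface and its returns
cannot be avoided. Viana~\cite{V} overcame this difficulty for maps near certain skew
products over a strongly expanding circle map. Alves~\cite{A00} constructed invariant
densities for these maps, and general theories followed~\cite{ABV, Ts}. It is a different
problem to find such behavior in a family that is given in advance and has no uniformly
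expanding factor. The basic example is
\begin{equation}\label{e:tatjer}
T_{a,b}(x,y) = (a+y^2,\; x+by).
\end{equation}
Tatjer~\cite{Ta} obtained it as the limit of return maps near a generalized homoclinic
tangency in dimension three, for a saddle with a two-dimensional unstable manifold. It
plays the part there that the quadratic family plays on surfaces. The work of Pumari\~no and
Tatjer~\cite{PT06, PT07} raised the question of whether $T_{a,b}$ has strange attractors with
two positive Lyapunov exponents for a parameter set of positive area. We answer this question
affirmatively, and we prove the corresponding statement in every dimension.

\section{Statement of results}\label{s:results}

Fix $k \geq 2$ and define $F_{a,b} : \R^k \to \R^k$ by
\begin{equation*}
F_{a,b}(x_1, \ldots, x_k) = (x_2, \ldots, x_k,\; a + x_1^2 + b x_k).
\end{equation*}
The iterate $F_{a,0}^k$ is a product of $k$ quadratic maps, and $b$ is a coupling strength.
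For $k=2$, the linear map $(x,y) \mapsto (y, x+by)$ conjugates $T_{a,b}$ to $F_{a,b}$.

Let $f$ be a smooth map in dimension $k$. We call a compact set $\Omega = f(\Omega)$ a
\term{strange attractor of rank $k$} if the following hold.
\begin{enumerate}
\item[\textbf{(SA1)}] $\Omega$ has nonempty interior.
\item[\textbf{(SA2)}] $\Omega$ is the support of an ergodic, absolutely continuous invariant
probability measure $\mu$.
\item[\textbf{(SA3)}] All $k$ Lyapunov exponents of $\mu$ are positive.
\end{enumerate}
In particular, the stable set of $\Omega$ has nonempty interior. Moreover, a set of points
of positive volume have orbits that are dense in $\Omega$, are distributed according to
$\mu$, and have $k$ positive exponents.

\begin{mtheorem}\label{t:main}
Every neighborhood of $(-2,0)$ contains a nonempty open set $\Delta$ such that $F_{a,b}$ has
a strange attractor of rank $k$ for all $(a,b) \in \Delta$. Furthermore, there exist an
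integer $r$ and a closed ball $D \subset \R^k$ such that, for $(a,b) \in \Delta$, every
real-analytic map sufficiently $C^r$-close to $F_{a,b}$ on $D$ has a strange attractor of
rank $k$.
\end{mtheorem}

Theorem~\ref{t:main} rests on a complete description of the singular limits of the family.
Give $C^\infty(\R^k, \R^k)$ the topology of locally uniform convergence of all derivatives.
For a set $\cG$ of maps, let $\cR(\cG)$ be the closure of
\begin{equation*}
\{ \psi^{-1} \circ G^n \circ \psi : G \in \cG,\ n \geq 1,\ \psi \text{ affine and invertible} \}.
\end{equation*}
Composition is continuous in this topology, so
\begin{equation}\label{e:transitive}
\cG' \subset \cR(\cG) \quad \Longrightarrow \quad \cR(\cG') \subset \cR(\cG).
\end{equation}
Let $\cS$ be the closure of the semigroup generated by the diffeomorphisms of $\R^k$ and the
\term{fold} $x \mapsto (x_1^2, x_2, \ldots, x_k)$.

\begin{mtheorem}\label{t:universal}
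For every neighborhood $W$ of $(-2,0)$, we have
$\cR(\{ F_{a,b} : (a,b) \in W \}) = \cS$.
\end{mtheorem}

The second part of Theorem~\ref{t:main} transfers the conclusion to other families. As an
example, let $\T = \R / 2\pi\Z$ and consider the maps
\begin{equation*}
f_{\alpha, L}(x) = x + \alpha + L \Phi(x), \qquad x, \alpha \in \T^k.
\end{equation*}
These are the counterparts, for a kicked invariant torus, of the circle maps in~\cite{OS}.

\begin{corollary}\label{c:torus}
Let $\Phi : \T^k \to \R^k$ be real-analytic. Suppose that at some point $x_0$,
\begin{enumerate}[(1)]
\item $D\Phi(x_0)$ is nilpotent and its kernel is spanned by one vector $e$,
\item $D^2\Phi(x_0)(e,e)$ is not in the image of $D\Phi(x_0)$, and
\item the $k$ non-leading coefficients of the characteristic polynomial of $D\Phi(x)$ are
local coordinates.
\end{enumerate}
Then for every sufficiently large $L$, there is a nonempty open set of $\alpha$ for which
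$f_{\alpha,L}$ has a strange attractor of rank $k$.
\end{corollary}

\begin{remark}
The attractors we construct have very high period. We make no claim about the large
attractors observed numerically in~\cite{PT07}. Also, Theorem~\ref{t:main} concerns the
noninvertible limit family. We do not prove that two positive exponents persist for the
three-dimensional diffeomorphisms from which~\eqref{e:tatjer} is derived.
\end{remark}

We compare these statements with earlier results. Pumari\~no and Tatjer~\cite{PT06} found a
two-dimensional strange attractor for $T_{-4,-2}$, using a conjugacy with a piecewise affine
map. On the line $b=0$, examples come from products of the maps in Jakobson's theorem. These
parameters form a set of zero area. Persistence has been proved for expanding baker maps,
which are piecewise affine models of~\eqref{e:tatjer}; see~\cite{PRTV, PRV}. To our knowledge,
the evidence for persistence in the quadratic family itself has been numerical.

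The idea of approximating arbitrary dynamics by rescaled iterates, by way of long
compositions of H\'enon-like maps, is due to Turaev~\cite{Tu03, Tu15} and to Gonchenko, Turaev,
and Shilnikov~\cite{GTS}; see also the recent work of Mints and Turaev~\cite{MT}.
In~\cite{Tu03, Tu15, GTS} the necessary freedom is obtained by perturbing in a space of maps of
infinite dimension. In Theorem~\ref{t:universal} only $a$ and $b$ may vary, whatever the value
of $k$.

\section{Derivation of the singular limit}\label{s:limit}

Let $\cF_m$ be the set of compositions
$F_{a_{m-1},b_{m-1}} \circ \cdots \circ F_{a_0,b_0}$, and let $\cF_m(W)$ be the subset for which
every $(a_n,b_n)$ lies in $W$. Iterating such a map amounts to solving
\begin{equation}\label{e:rec}
x_{n+k} = a_n + x_n^2 + b_n x_{n+k-1}
\end{equation}
with $m$-periodic coefficients. The state at time $n$ is $(x_n, \ldots, x_{n+k-1})$.

\begin{proposition}[Doubling of parameters]\label{p:double}
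For every $m \geq 1$ and every neighborhood $W$ of $(-2,0)$, we have
$\cF_{2m} \subset \cR(\cF_m(W))$.
\end{proposition}

We follow an orbit that passes $2m$ times through the critical set. The $2m$ coefficients
of~\eqref{e:rec} will be spent on closing this orbit, and they control the $2m$ constant
terms of the limit. The $2m$ couplings of the limit will be controlled by the phases of the
relaxations. Throughout this section, $c$ and $C$ denote positive constants independent of
the large integer $N$, and $u \asymp v$ means $c \leq u/v \leq C$.

\subsection{The reference orbit}\label{ss:reference}

Let $N$ be a large multiple of $m$ and set $K = kN+1$. Every integer has a unique
representation $iK + kj$ with $0 \leq j < K$. For any sequence $(x_n)$, write
$x^i_j = x_{iK+kj}$, so that $x^i_{K+j} = x^{i+k}_j$. We call $x^i_0, \ldots, x^i_K$ the $i$th
\term{strand}. Since $K \equiv 1 \pmod m$, equation~\eqref{e:rec} reads
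\begin{equation}\label{e:strand}
x^i_{j+1} = a_{i+kj} + (x^i_j)^2 + b_{i+kj} \, x^{i-1}_{j+N+1}, \qquad 0 \leq j < K.
\end{equation}
The step $j=0$ will be a passage through the fold, and the remaining steps form the
relaxation. We take
\begin{equation}\label{e:params}
a_n = -2 + 4^{-N} A_n, \qquad b_n = 4^{-N} B_n,
\end{equation}
where $A$ and $B$ are $m$-periodic and $(A,B)$ ranges over a bounded subset of $\R^{2m}$.

Fix positive \term{phases} $\phi_i$, indexed by $i \in \Z / 2m\Z$, such that each
$\phi_i/\pi$ is rational but not dyadic. Let $\phi_{i,N}$ be a solution of
$\cos(2^{(k-1)N} \phi_{i,N}) = 0$ that is nearest to $\phi_i$. Define
\begin{equation*}
\bar x^i_0 = 0, \qquad \bar x^i_j = 2 \cos \vartheta^i_j, \qquad
\vartheta^i_j = 2^{j-1} (\pi + 2^{-N} \phi_{i,N}) \qquad (1 \leq j \leq K).
\end{equation*}
This is consistent because $\bar x^i_K = 0$. We have $\bar x^i_{j+1} = (\bar x^i_j)^2 - 2$ for
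$1 \leq j < K$, and
\begin{equation}\label{e:angles}
|\cos \vartheta^i_j| \geq c \quad (1 \leq j < K), \qquad
|\sin \vartheta^i_j| \asymp \min (1, 2^{j-N}) \quad (1 \leq j \leq K).
\end{equation}
To verify~\eqref{e:angles}, observe that no number $2^l \phi_i$ with $l \in \Z$ lies in
$\frac{\pi}{2} \Z$. These numbers tend to $0$ as $l \to -\infty$ and take finitely many values
modulo $2\pi$ for $l \geq 0$. Since $|\phi_{i,N} - \phi_i| \leq \pi 2^{-(k-1)N}$, the estimates
follow for $j \leq K - j_0$, where $j_0$ is a large constant. For $K - j_0 < j \leq K$ they hold
because $\vartheta^i_j$ is an odd multiple of $\pi / 2^{K-j+1}$.

The double angle formula and~\eqref{e:angles} give
\begin{equation}\label{e:D}
D^i_{j,l} := \prod_{p=j}^{l-1} 2 \bar x^i_p
= 2^{l-j} \frac{\sin \vartheta^i_l}{\sin \vartheta^i_j}, \qquad
|D^i_{j,l}| \geq c \, 2^{l-j} \qquad (1 \leq j \leq l \leq K).
\end{equation}
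Set $c_0 = 1$ and $c_j = -4^{-j}$ for $j \geq 1$. For fixed $j \geq 0$, as $N \to \infty$,
\begin{equation}\label{e:fixedj}
\frac{1}{D^i_{1,j+1}} \to c_j, \qquad
\bar x^{i}_{j+N+1} \to 2 \cos (2^j \phi_{i}), \qquad
4^{-N} D^{i}_{1,j+N+1} \to - \frac{2^j \sin (2^j \phi_{i})}{\phi_{i}}.
\end{equation}
Define a linear map $\Lambda_\phi : \R^{2m} \to \R^{2m}$ by
\begin{equation*}
\Lambda_\phi (A,B)_i = \sum_{j=0}^\infty c_j \bigl( A_{i+kj} + 2 B_{i+kj} \cos (2^j \phi_{i-1}) \bigr),
\qquad i \in \Z / 2m\Z.
\end{equation*}

\begin{lemma}\label{l:shadow}
For large $N$ there is a $2mK$-periodic sequence $\hat x$, depending continuously on $(A,B)$,
such that $\hat x^i_0 = 0$, $|\hat x_n - \bar x_n| \leq C 4^{-N}$, and~\eqref{e:strand} holds for
$1 \leq j < K$. The defects at the folds,
\begin{equation*}
\delta_i := a_i + b_i \, \hat x^{i-1}_{N+1} - \hat x^i_1,
\end{equation*}
satisfy $4^N \delta_i \to \Lambda_\phi (A,B)_i - \phi_i^2$ uniformly for bounded $(A,B)$.
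\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:shadow}]
Write $\hat x = \bar x + e$ with $e^i_0 = e^i_K = 0$, and set
$p^i_j = 4^{-N} (A_{i+kj} + B_{i+kj} \, \hat x^{i-1}_{j+N+1})$. The equations to be solved are
$e^i_{j+1} = 2 \bar x^i_j e^i_j + (e^i_j)^2 + p^i_j$ for $1 \leq j < K$. They are equivalent to
\begin{equation*}
e^i_j = - \sum_{l=j}^{K-1} \frac{(e^i_l)^2 + p^i_l}{D^i_{j,l+1}}.
\end{equation*}
By~\eqref{e:D}, if $C$ and then $N$ are large, the right side is a contraction of the ball
$\| e \|_\infty \leq C 4^{-N}$ into itself. This gives $\hat x$. Since
$\bar x^i_1 = -2 + 4^{-N} \phi_i^2 + o(4^{-N})$, we have
\begin{equation*}
\delta_i = p^i_0 - e^i_1 - 4^{-N} \phi_i^2 + o(4^{-N})
= \sum_{l=0}^{K-1} \frac{p^i_l}{D^i_{1,l+1}} - 4^{-N} \phi_i^2 + o(4^{-N}).
\end{equation*}
The limit follows from~\eqref{e:fixedj} by dominated convergence.
\end{proof}

The closing condition $\phi_i^2 = \Lambda_\phi (A,B)_i$ expresses the mechanism described in the
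introduction. Through a coupling of size $4^{-N}$, the phase of strand $i-1$ has an effect of
order one on the phase of strand $i$.

\subsection{The form of the singular limit}\label{ss:form}

Let $\phi$ be any vector of positive numbers for which $\Lambda_\phi$ is invertible. Let
$(A^\phi, B^\phi)$ solve $\Lambda_\phi (A,B)_i = \phi_i^2$ for all $i$, and define
\begin{equation}\label{e:beta}
t_i = \prod_{l=0}^\infty \phi_{i+kl}^{\, 2^{-l-1}}, \qquad
\beta_i (\phi) = - \frac{t_{i-1}^2}{t_i^2 \, \phi_{i-1}}
\sum_{j=0}^\infty c_j 2^j B^\phi_{i+kj} \sin (2^j \phi_{i-1}).
\end{equation}
These are continuous functions of $\phi$.

\begin{lemma}\label{l:limit}
Suppose that $\Lambda_\phi$ is invertible and that each $\phi_i / \pi$ is rational but not
dyadic. Then for all real $a'_0, \ldots, a'_{2m-1}$,
\begin{equation*}
F_{a'_{2m-1}, \beta_{2m-1}(\phi)} \circ \cdots \circ F_{a'_0, \beta_0(\phi)} \in \cR (\cF_m(W)).
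\end{equation*}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:limit}]
We first choose the scales. By Lemma~\ref{l:shadow} and~\eqref{e:angles}, replacing $\bar x$
by $\hat x$ changes each product in~\eqref{e:D} by a factor $1 + O(N 4^{-N})$. Thus, with
$S = 2^{-(k+1)N}$, the numbers $P_i = \prod_{j=1}^{K-1} 2 \hat x^i_j$ satisfy
$|P_i| = (1+o(1)) / (S \phi_i)$. Define $s_i$ by
\begin{equation*}
|s_i| = \prod_{l=0}^\infty |P_{i+kl}|^{-2^{-l-1}}, \qquad
\operatorname{sgn} s_i = \operatorname{sgn} P_{i-k}.
\end{equation*}
Then $s_{i+k} = P_i s_i^2$ and $|s_i| = (1+o(1)) S t_i$. Set
\begin{equation*}
\sigma^i_0 = s_i, \qquad \sigma^i_1 = s_i^2, \qquad
\sigma^i_{j+1} = 2 \hat x^i_j \sigma^i_j \quad (1 \leq j < K).
\end{equation*}
Since $\sigma^i_K = s_{i+k}$, this defines a $2mK$-periodic sequence $(\sigma_n)$ of nonzero
numbers. By~\eqref{e:angles} and~\eqref{e:D},
\begin{equation}\label{e:scales}
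|\sigma^i_j| \asymp S^2 \, 2^{j + \min (j,N)} \qquad (1 \leq j \leq K).
\end{equation}

Next we choose the parameters so that $\delta_i = a'_i s_i^2$ for all $i$. After multiplication
by $4^N$, these equations take the form $\Lambda_\phi (A,B)_i = \phi_i^2 + o(1)$. The error is
continuous in $(A,B)$ and uniformly small on bounded sets. Brouwer's fixed point theorem gives
exact solutions $(A,B)$ that converge to $(A^\phi, B^\phi)$ as $N \to \infty$. For large $N$
the parameters~\eqref{e:params} lie in $W$.

Now substitute $x_n = \hat x_n + \sigma_n X_n$ into~\eqref{e:strand}. The result is
\begin{equation}\label{e:rescaled}
\begin{aligned}
X^i_1 &= a'_i + (X^i_0)^2 + \beta^i_0 X^{i-1}_{N+1}, \\
X^i_{j+1} &= X^i_j + \ve^i_j (X^i_j)^2 + \beta^i_j X^{i-1}_{j+N+1} \qquad (1 \leq j < K),
\end{aligned}
\end{equation}
where
\begin{equation*}
\ve^i_j = \frac{\sigma^i_j}{2 \hat x^i_j}, \qquad
\beta^i_j = 4^{-N} B_{i+kj} \frac{\sigma^{i-1}_{j+N+1}}{\sigma^i_{j+1}}.
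\end{equation*}
By~\eqref{e:scales}, $\sum_j |\ve^i_j| \leq CS$. If $j+N+1 \leq K$, then~\eqref{e:scales} gives
$|\beta^i_j| \leq C 2^{-\min(j,N)}$. Otherwise the numerator is $\sigma^{i-1+k}_{j+N+1-K}$, whose
lower index lies between $1$ and $j$, and so $|\beta^i_j| \leq C 4^{-N}$. In both cases
\begin{equation}\label{e:betabound}
|\beta^i_j| \leq C 2^{- \min (j,N)}.
\end{equation}
For fixed $j$,
\begin{equation*}
\beta^i_j = (1+o(1)) \, B_{i+kj} \, \frac{s_{i-1}^2}{s_i^2} \,
\frac{4^{-N} D^{i-1}_{1,j+N+1}}{D^i_{1,j+1}}.
\end{equation*}
Hence~\eqref{e:fixedj} and~\eqref{e:betabound} imply $\sum_{j=0}^N \beta^i_j \to \beta_i (\phi)$.

Consider the $K$ steps from time $iK$ to time $(i+1)K$, and denote the rescaled state at time
$iK$ by $Z = (Z_1, \ldots, Z_k)$. We have
\begin{equation*}
Z_1 = X^i_0, \qquad Z_{l+1} = X^{i+l-k}_{(k-l)N+1} \quad (1 \leq l \leq k-1).
\end{equation*}
During this block, strand $i$ makes the steps $j = 0, \ldots, N$. Each of the other $k-1$
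strands makes $N$ steps, all with $N < j < K$. Let $Z$ range over a bounded subset of
$\mathbb{C}^k$. As long as all variables stay below a fixed bound,~\eqref{e:rescaled}
and~\eqref{e:betabound} show that the other strands change by $O(N 2^{-N})$. In particular,
strand $i-1$ remains equal to $Z_k + o(1)$. Therefore
\begin{equation*}
X^i_{j+1} = a'_i + Z_1^2 + (\beta^i_0 + \cdots + \beta^i_j) Z_k + o(1) \qquad (0 \leq j \leq N).
\end{equation*}
These partial sums are uniformly bounded. By induction on the steps, a sufficiently large
fixed bound therefore persists throughout the block when $N$ is large.

Since $K \equiv 1 \pmod k$, the state at time $(i+1)K$ is
\begin{equation*}
(Z_2, \ldots, Z_k,\; a'_i + Z_1^2 + \beta_i(\phi) Z_k) + o(1).
\end{equation*}
The block maps are polynomial and the convergence is locally uniform on $\mathbb{C}^k$, so all
derivatives converge as well. Finally, the affine charts at times $0$ and $2mK$ coincide. The
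composition of the $2m$ block maps is thus an affine conjugate of the $2K$th iterate of an
element of $\cF_m(W)$.
\end{proof}

\subsection{The phases as free parameters}\label{ss:phases}

\begin{proof}[Proof of Proposition~\ref{p:double}]
The phases allowed in Lemma~\ref{l:limit} are dense in the open set on which $\beta$ is
defined, $\beta$ is continuous, and $\cR(\cF_m(W))$ is closed. It is therefore enough to show
that $\beta$ takes every value in $\R^{2m}$.

Choose $p_i \in \{0,1\}$ with $p_{i+m} = 1 - p_i$, and put $n_i = 4 + p_i - 2 p_{i-1}$. For an
odd positive integer $R$ and small $u \in \R^{2m}$, let
\begin{equation*}
\phi_i = \pi R n_i + u_i .
\end{equation*}
The map $\Lambda_\phi$ depends continuously on $u$ and does not depend on $R$. At $u=0$,
\begin{equation*}
\Lambda_\phi (A,B)_i = \sum_{j=0}^\infty c_j (A+2B)_{i+kj} - 4 p_{i-1} B_i .
\end{equation*}
Every residue class modulo $m$ contains an index $i$ with $p_{i-1} = 1$. For this index,
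$\Lambda_\phi (A,B)_{i+m} - \Lambda_\phi (A,B)_i = 4 B_i$. So $\Lambda_\phi(A,B)$ determines $B$.
It then determines $A$, because $\sum_{j \geq 1} |c_j| < c_0$. Thus $\Lambda_\phi$ is invertible.
For the same index, $n_i \leq 3$ and $n_{i+m} \geq 4$, so
\begin{equation*}
4 B^\phi_i = \pi^2 R^2 (n_{i+m}^2 - n_i^2) > 0 .
\end{equation*}
By continuity, for all $u$ in a fixed neighborhood of $0$ and all odd $R$, the map
$\Lambda_\phi$ is invertible and
\begin{equation*}
B^\phi_i \asymp R^2, \qquad \phi_i \asymp R, \qquad t_i \asymp R,
\end{equation*}
with constants independent of $u$ and $R$.

Write $v = u_{i-1}$. The negative of the sum in~\eqref{e:beta} is
\begin{equation}\label{e:sinesum}
\pm B^\phi_i \sin v + \sum_{j=1}^\infty 2^{-j} B^\phi_{i+kj} \sin (2^j v).
\end{equation}
Suppose $v>0$. Every term with $j \geq 1$ and $2^j v \leq 1$ is at least $c R^2 v$. The absolute
values of the remaining terms add up to at most $C R^2 v$. The number of terms of the first kind
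tends to infinity as $v \to 0$. Hence there is a small $v_0 > 0$, independent of $R$, such
that~\eqref{e:sinesum} is at least $R^2 v_0$ when $v = v_0$. In the same way it is at most
$-R^2 v_0$ when $v = -v_0$.

On the cube $[-v_0, v_0]^{2m}$ we therefore have $\pm \beta_i \geq cR$ on the face
$u_{i-1} = \pm v_0$. By the Poincar\'e--Miranda theorem, the image of the cube under $\beta$
contains $[-cR, cR]^{2m}$. Since $R$ is arbitrary, the proof is complete.
\end{proof}

\subsection{Iteration of the singular limit}\label{ss:iterate}

Call a map of the form
\begin{equation*}
x \mapsto (x_2, \ldots, x_k,\; q(x_1) + b x_k), \qquad b \in \R, \quad \deg q \leq 2,
\end{equation*}
a \term{letter}, and call a composition of $m$ letters a \term{word} of length $m$. The
following algebraic lemma is proved in Appendix~\ref{s:proofs}.

\begin{lemma}\label{l:words}
Every word is equal to a word whose length is a power of $2$. The closure of the set of words
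contains $\cS$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:universal}]
Each $F_{a,b}$ is the fold followed by an invertible affine map, so $\cR(\cF_1(W)) \subset \cS$.
Conversely, Proposition~\ref{p:double} and~\eqref{e:transitive} give
$\cR(\cF_{2^p}) \subset \cR(\cF_1(W))$ for all $p \geq 1$. By Lemma~\ref{l:words}, it remains to
show that words of length $m$ belong to $\cR(\cF_m)$.

Substitute $x_n = \xi_n + \sigma_n X_n$ into~\eqref{e:rec}, where now $\xi$ and $\sigma$ are
$m$-periodic. In the new recurrence, the coefficients of $X_n^2$, $X_n$, and $X_{n+k-1}$ are
\begin{equation*}
\frac{\sigma_n^2}{\sigma_{n+k}}, \qquad \frac{2 \xi_n \sigma_n}{\sigma_{n+k}}, \qquad
\frac{b_n \sigma_{n+k-1}}{\sigma_{n+k}} .
\end{equation*}
The first can be any $m$-periodic sequence of nonzero numbers, by the formula used to define
$s_i$ in Lemma~\ref{l:limit}. We can then prescribe the second by choosing $\xi_n$, the third by
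choosing $b_n$, and the constant term by choosing $a_n$. Words with vanishing quadratic
coefficients are obtained as limits.
\end{proof}

\section{Theory of nonuniformly expanding attractors}\label{s:theory}

Let $V$ be a compact domain in a Riemannian manifold of dimension $k$. Let $f$ be a $C^2$ map
defined near $V$ with $f(V) \subset \interior V$, whose critical set
$\cC = \{ \det Df = 0 \}$ has zero volume. Let $\dist_\delta (x, \cC)$ equal $\dist(x,\cC)$ if
this distance is less than $\delta$, and $1$ otherwise. We use three hypotheses.

\begin{enumerate}
\item[\textbf{(H1)}] \textbf{Nondegenerate critical set.} There exist $C, \gamma > 0$ such that
for $x \in V \setminus \cC$, the number $C \dist(x,\cC)^{-\gamma}$ bounds $\| Df(x) \|$ and
$\| Df(x)^{-1} \|$. It also bounds the Lipschitz constants of $\log \| Df^{-1} \|$ and
$\log |\det Df|$ on the set of points of $V$ within distance $\frac12 \dist (x, \cC)$ of $x$.
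\item[\textbf{(H2)}] \textbf{Nonuniform expansion.} There exists $c>0$ such that for almost every
$x \in V$,
\begin{equation*}
\limsup_{n \to \infty} \frac1n \sum_{j=0}^{n-1} \log \| Df (f^j x)^{-1} \| \leq -c .
\end{equation*}
\item[\textbf{(H3)}] \textbf{Slow recurrence.} For every $\ve > 0$ there exists $\delta > 0$ such
that for almost every $x \in V$,
\begin{equation*}
\limsup_{n \to \infty} \frac1n \sum_{j=0}^{n-1} - \log \dist_\delta (f^j x, \cC) \leq \ve .
\end{equation*}
\end{enumerate}

\begin{theorem}[{\cite[Theorem C and Section 5]{ABV}; see also~\cite{A20}}]\label{t:abv}
Assume \textbf{(H1)}--\textbf{(H3)}. Then $f$ has finitely many ergodic, absolutely continuous
invariant probability measures whose basins cover almost all of $V$. Every forward invariant
subset of $V$ of positive volume has full volume in some ball.
\end{theorem}

The support of each such measure $\mu$ is closed, is forward invariant, and has positive
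volume. It therefore contains a ball. By \textbf{(H2)} and absolute continuity, every Lyapunov
exponent of $\mu$ is at least $c$. Thus the support is a strange attractor of rank $k$.

Suppose in addition that $f = F^n$, where $F$ is real-analytic and $\det DF \not\equiv 0$. Then
$\frac1n \sum_{j<n} F^j_* \mu$ is ergodic for $F$, is absolutely continuous, and has positive
exponents. So $F$ also has a strange attractor of rank $k$.

\section{Verification of the expansion hypotheses}\label{s:verify}

\subsection{A model map}\label{ss:model}

We need an element of $\cS$ for which \textbf{(H2)} and \textbf{(H3)} are stable under
perturbation. Following Viana~\cite{V}, we use a skew product over an expanding circle map and
study its action on admissible curves. Expansion in the fibers comes from a Morse function with
a large amplitude, as in~\cite{OS}.

Let $V = \T \times [-2,2]^{k-1}$, with coordinates $(\theta, y)$. For small $\eta > 0$ and
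$L \geq 1$, set $\rho(\theta) = 1 + L (1 - \cos \theta)$ and
\begin{equation*}
\omega_1 = \rho(\theta) (1 - \eta y_1 \sin 2\theta), \qquad
\omega_j = \rho(\theta) (1 + \eta y_j) \quad (2 \leq j \leq k-1).
\end{equation*}
Let $g(\theta,y) = (-\cos \omega_1, \ldots, -\cos \omega_{k-1})$. For $d \geq 2$ a power of $2$,
define $G : V \to \interior V$ by
\begin{equation*}
G(\theta, y) = (d\theta,\; g(d\theta, y)).
\end{equation*}
The factor $\sin 2\theta$ records the folds by which we wrap a planar annulus $d$ times around
itself.

Embed $\T \times \R^{k-1}$ in $\R^k$ by
\begin{equation*}
\iota (\theta, y) = (e^{y_1} \cos \theta,\; e^{y_1} \sin \theta,\; y_2, \ldots, y_{k-1}).
\end{equation*}
Let $Y \subset \R^{k-1}$ be a compact box. We say that a smooth map
$H : \T \times Y \to \T \times \R^{k-1}$ is \term{realizable} if $\iota \circ H \circ \iota^{-1}$
is a $C^\infty$ limit of elements of $\cS$ on $\iota (\T \times Y)$. We prove the next statement
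in Appendix~\ref{s:proofs}.

\begin{proposition}\label{p:realize}
The map $G$ is realizable.
\end{proposition}

The matrix $D_y g$ is diagonal, and for small $\eta$ its entries are bounded by $L$. Put
\begin{equation*}
J_0 = L^{1-k} \det D_y g
= - \sin 2\theta \, \Bigl( \frac{\eta \rho}{L} \Bigr)^{k-1} \prod_{j=1}^{k-1} \sin \omega_j .
\end{equation*}

\begin{lemma}\label{l:morse}
For small fixed $\eta$ there exists $C_1$, independent of $L \geq 1$ and $y \in [-2,2]^{k-1}$,
such that $\int_\T \bigl| \log |J_0 (\theta,y)| \bigr| \, d\theta \leq C_1$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:morse}]
Since $1 - \cos\theta \leq \rho/L \leq 3$, only the factors $\sin \omega_j$ need attention. The
function $L^{-1} \partial_\theta \omega_j$ is $O(\eta)$-close to $\sin \theta$ in $C^1$, uniformly
in $L$ and $y$. Thus $\omega_j(\cdot, y)$ has two arcs of monotonicity, and the set where
$|\partial_\theta \omega_j| < L \sqrt\delta$ has measure at most $C \sqrt\delta$. On each arc, the
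values of $\omega_j$ that lie within $\delta$ of $\pi\Z$ form a set of measure at most $CL\delta$.
The part of its preimage where $|\partial_\theta \omega_j| \geq L \sqrt\delta$ has measure at most
$C \sqrt\delta$. Hence $\{ \theta : |\sin \omega_j| < \delta \}$ has measure at most
$C \sqrt\delta$, with $C$ independent of $L$ and $y$. The lemma follows.
\end{proof}

Fix $\eta$, and then fix $L$ so that
\begin{equation}\label{e:L}
\log (L/4) \geq 2 C_1 + 3 .
\end{equation}
For every $y$, the function $J_0 (\cdot, y)$ is analytic and not identically zero. By compactness
there exists $\nu \geq 1$ such that
\begin{equation}\label{e:order}
\min_V \, \max_{0 \leq l \leq \nu} |\partial_\theta^l J_0| > 0 .
\end{equation}
Set $r = \nu + 2$ and $M = 1 + \max_{1 \leq l \leq r} \sup_V |\partial_\theta^l g|$. We will now
choose $d$ large, and after that a small $C^r$ neighborhood $\cN$ of $G$. For
$\tilde G \in \cN$, write
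\begin{equation*}
J = d^{-1} L^{1-k} \det D \tilde G .
\end{equation*}
When $\tilde G = G$, we have $J(\theta,y) = J_0 (d\theta, y)$.

\subsection{Admissible curves}\label{ss:curves}

An \term{admissible curve} is the graph of a function $\gamma : I \to [-2,2]^{k-1}$, where
$I \subset \R$ is an interval with $2\pi \leq |I| \leq 4\pi$ and $|\gamma^{(l)}| \leq M$ for
$1 \leq l \leq r$.

\begin{lemma}\label{l:curves}
If $d$ is large and $\cN$ is small, then the following hold for every $\tilde G \in \cN$ and
every admissible curve $\gamma$. Let $\Theta (\theta)$ be a lift of the first coordinate of
$\tilde G (\theta, \gamma(\theta))$.
\begin{enumerate}[(a)]
\item We have $\Theta' \geq 2$ and $|(\log \Theta')'| \leq 1/20$.
\item The interval $\Theta(I)$ can be divided into intervals $I'$ over each of which the image
of the curve is admissible.
\item On each $I'$, the quantity $J (\theta, \gamma(\theta))$, regarded as a function of
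$\Theta$, satisfies
\begin{equation*}
|\{ |J| < \delta \}| \leq C \delta^{1/\nu} \quad (\delta > 0), \qquad
\frac{1}{|I'|} \int_{I'} \bigl| \log |J| \bigr| \, d\Theta \leq C_1 + 1 .
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:curves}]
For fixed $d$, the function $\Theta$ is uniformly $C^r$-close to $\theta \mapsto d\theta$ when
$\cN$ is small. This gives (a). Divide $\Theta(I)$ into intervals $I'$ with lengths in
$[2\pi, 4\pi]$. As a function of $\Theta \in I'$, the curve $\gamma$ is within $O(1/d)$ of a
constant $y_0$ in $C^r$. So by taking $d$ large and then $\cN$ small, we make the image curve
arbitrarily $C^r$-close to $g(\cdot, y_0)$, and $J$ arbitrarily $C^{r-1}$-close to
$J_0 (\cdot, y_0)$. The first fact gives (b).

By the second fact and~\eqref{e:order}, $I'$ is a union of boundedly many intervals on each of
which some derivative of $J$ of order at most $\nu$ is bounded away from zero. Recall the
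elementary sublevel estimate: if $l \geq 1$ and $|h^{(l)}| \geq c$ on an interval, then
$|\{ |h| < \delta \}| \leq C_l (\delta/c)^{1/l}$. It yields the first bound in (c), with $C$
independent of $d$, $\tilde G$, and $\gamma$.

That bound makes the functions $\log |J|$ uniformly integrable. The mean of $|\log |J||$ over
$I'$ is therefore arbitrarily close to the mean of $|\log |J_0 (\cdot, y_0)||$, which is at most
$C_1$ by Lemma~\ref{l:morse}.
\end{proof}

For $T \geq 0$, let $\varphi_T = \max \bigl( |\log |J|| - T, \, 0 \bigr)$.

\begin{lemma}[Time averages]\label{l:average}
Let $\tilde G \in \cN$ and $T \geq 0$. For almost every $x \in V$,
\begin{equation*}
\limsup_{n \to \infty} \frac1n \sum_{j=0}^{n-1} \varphi_T (\tilde G^j x)
\leq \min \bigl( 2C_1 + 2, \; C e^{-T/\nu} \bigr),
\end{equation*}
where $C$ does not depend on $T$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:average}]
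By Fubini's theorem, we may work on one circle $\T \times \{ y \}$ with normalized length. This
circle is admissible. Lemma~\ref{l:curves} gives successively finer partitions $\cP_n$ of it into
intervals that $\tilde G^n$ maps onto admissible curves. By part (a), the logarithm of the
derivative of the angular coordinate of $\tilde G^n$ varies by at most $4\pi/20 < \log 2$ on each
element of $\cP_n$.

Let $X_n = \varphi_T \circ \tilde G^n$. Part (c) and the distortion bound show that
$\E [X_n \mid \cP_{n+1}]$ is bounded by the right side of the inequality to be proved. The same
bound follows for $\E [X_n \mid \cP_n]$. They also show that the $X_n$ are bounded in $L^4$. It
remains to prove that the averages of $Y_n = X_n - \E [X_n \mid \cP_n]$ tend to zero almost
surely.

On an element of $\cP_{n+p}$, the function $J \circ \tilde G^n$ varies by at most $C 2^{-p}$. If
$|J \circ \tilde G^n| \geq 2^{-p/2}$ throughout the element, then $X_n$ varies there by at most
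$C 2^{-p/2}$. The other elements have total measure at most $C 2^{-p/(2\nu)}$ by part (c). Using
the $L^4$ bound on these elements, we obtain
\begin{equation*}
\| Y_n - \E [Y_n \mid \cP_{n+p}] \|_2 = \| X_n - \E [X_n \mid \cP_{n+p}] \|_2 \leq C e^{-cp} .
\end{equation*}
Since $\E [Y_{n+p} \mid \cP_{n+p}] = 0$, it follows that $|\E [Y_n Y_{n+p}]| \leq C e^{-cp}$.
Therefore any sum of $l$ consecutive variables $Y_n$ has second moment at most $Cl$. Chebyshev's
inequality and the Borel--Cantelli lemma now give almost sure convergence of the averages to zero
along the squares. The largest partial sum between $l^2$ and $(l+1)^2$ has second moment
$O(l^2)$, so it is almost surely $o(l^2)$ for the same reason.
\end{proof}

\subsection{Verification of (H1)--(H3)}\label{ss:finish}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Fix $d \geq L$ as in Lemma~\ref{l:curves}, and give $V$ the flat metric in which
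$(M\theta, y)$ are orthonormal coordinates. At regular points,
\begin{equation*}
DG^{-1} = \begin{pmatrix} d^{-1} & 0 \\ -(D_y g)^{-1} \partial_\theta g & (D_y g)^{-1} \end{pmatrix},
\qquad \| DG^{-1} \| \leq d^{-1} + 2 \| (D_y g)^{-1} \| \leq 3 \| (D_y g)^{-1} \| .
\end{equation*}
Hence the adjugate matrix satisfies $\| \adj DG \| \leq 3 d L^{k-2}$ everywhere. Shrink $\cN$ so
that every $\tilde G \in \cN$ maps $V$ into $\interior V$ and satisfies
$\| \adj D \tilde G \| \leq 4 d L^{k-2}$. Then
\begin{equation}\label{e:inverse}
\| D \tilde G^{-1} \| \leq \frac{4}{L |J|} .
\end{equation}

Let $W$ be an open neighborhood of $(-2,0)$. By Proposition~\ref{p:realize} and
Theorem~\ref{t:universal}, there exist $(a,b) \in W$, $n \geq 1$, and an affine map $\psi$ such
that
\begin{equation*}
\tilde G = (\psi \circ \iota)^{-1} \circ F^n \circ (\psi \circ \iota)
\end{equation*}
lies in the interior of $\cN$ when $F = F_{a,b}$. This remains true for every $F$ that is
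$C^r$-close to $F_{a,b}$ on a large ball $D$. In particular, it holds on an open set
$\Delta \subset W$ of parameters. Let $F$ be such a map, and assume that it is real-analytic. We
check the hypotheses of Section~\ref{s:theory} for $f = F^n$ on $\psi(\iota(V))$, with the metric
transported from $V$.

Up to a smooth nonvanishing factor, $J$ is the analytic function $\det Df$. It is not identically
zero by Lemma~\ref{l:curves}(c), so $\cC$ has zero volume. The \L ojasiewicz inequality and the
mean value theorem give
\begin{equation}\label{e:loj}
c \dist (\cdot, \cC)^{\gamma} \leq |J| \leq C \dist (\cdot, \cC)
\end{equation}
for some exponent $\gamma > 0$. The local Lipschitz constants of $\log \| Df^{-1} \|$ and
$\log |\det Df|$ are at most $C \| Df^{-1} \|$. Thus~\eqref{e:inverse} and~\eqref{e:loj} imply
\textbf{(H1)}.

Hypothesis \textbf{(H2)}, with $c=1$, follows from~\eqref{e:L},~\eqref{e:inverse}, and
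Lemma~\ref{l:average} with $T=0$.

Given $T$, the upper bound in~\eqref{e:loj} shows that
$- \log \dist_\delta (\cdot, \cC) \leq 2 \varphi_T$ for all sufficiently small $\delta$. So
Lemma~\ref{l:average} with $T$ large gives \textbf{(H3)}. Theorem~\ref{t:abv} and the observations
that follow it complete the proof.
\end{proof}

\appendix
\section{Some proofs}\label{s:proofs}

\begin{proof}[Proof of Lemma~\ref{l:words}]
The cyclic shift $\tau(x) = (x_2, \ldots, x_k, x_1)$ is a letter. A word of length $k$ in which all
letters but one equal $\tau$ replaces a single coordinate $x_j$ by $q(x_j) + b x_{j-1}$, with
indices modulo $k$. Every $j$ occurs in this way. The invertible diagonal matrices and the shears
$x_j \mapsto x_j + b x_{j-1}$ generate $GL_k(\R)$. Hence every invertible affine map is a word
whose length is divisible by $k$.

In particular, the identity $\tau^k = \tau \circ \tau^{-1}$ is a word of length $k$ and also a word
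of length congruent to $1$ modulo $k$. It is therefore a word of every sufficiently large length.
Appending the identity proves the first assertion.

Let $\cS_0$ be the closure of the set of words. It is a closed semigroup that contains the fold,
so we must show that it contains all diffeomorphisms. We use the Lie algebra argument of
Anders\'en and Lempert~\cite{AL}. Let $\mathfrak g$ be the set of polynomial vector fields whose
time-$t$ maps, for all $t \in \R$, are $C^\infty$ limits of elements of $\cS_0$ on every compact
set on which they are defined. The product formulas for the flows of a sum and of a bracket
converge with all derivatives on such sets, so $\mathfrak g$ is a Lie algebra. It contains the
affine fields and is invariant under linear changes of coordinates. It contains
$x_1^2 \partial_1$, because the Euler steps $x_1 \mapsto x_1 + \ve x_1^2$ are words.

The identities
\begin{equation*}
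[x_2 \partial_1, [x_2 \partial_1, x_1^2 \partial_1]] = 2 x_2^2 \partial_1, \qquad
[x_2^2 \partial_2, x_2^n \partial_1] = n x_2^{n+1} \partial_1
\end{equation*}
show that $x_2^n \partial_1 \in \mathfrak g$ for all $n$. Powers of linear forms span the
polynomials, so $p \, \partial_1 \in \mathfrak g$ for every polynomial $p = p(x_2, \ldots, x_k)$.
Now use, in this order,
\begin{gather*}
[p \, \partial_1, x_1^2 \partial_1] = 2 p x_1 \partial_1, \qquad
[x_1^n \partial_2, x_2 \partial_1] = x_1^n \partial_1 - n x_1^{n-1} x_2 \partial_2, \\
[p \, \partial_1, x_1^{n+1} \partial_1] = (n+1) p x_1^n \partial_1 .
\end{gather*}
The first identity, with the coordinates permuted, gives $x_1^{n-1} x_2 \partial_2 \in \mathfrak g$.
The second then gives $x_1^n \partial_1 \in \mathfrak g$. The third shows that $\mathfrak g$
contains every polynomial field.

After composition with an affine map, a diffeomorphism $H$ satisfies $H(0)=0$ and $DH(0) = I$. The
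isotopy $H_t(x) = H(tx)/t$ joins it to the identity. On any compact set, its generating field can
be approximated, with any finite number of spatial derivatives, by polynomial fields that are
piecewise constant in $t$. Hence $H \in \cS_0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:realize}]
Limits of realizable maps are realizable. So are compositions, provided that the image of the
first map lies in the interior of the domain of the second. We also use a standard consequence of
the smooth Schoenflies theorem. If two smooth embeddings of a closed annulus into the plane send
the same boundary circle to the inner boundary, then they differ by a diffeomorphism of the
plane. In each step below, the coordinates that are not mentioned are unchanged.

\emph{Step 1. A map $y_j \mapsto h(\theta, y_j)$ with $\partial h / \partial y_j > 0$ is
realizable.} For $j=1$, this follows from the statement about annuli. For $j \geq 2$, extend
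$h(\theta, \cdot)$ to increasing diffeomorphisms of $\R$, smoothly in $\theta$, and interpolate
linearly with the identity near the axis $x_1 = x_2 = 0$. This gives a diffeomorphism of $\R^k$.

\emph{Step 2. A map $y_j \mapsto - \cos \omega(\theta, y_j)$ is realizable if $\omega > 0$,
$\partial \omega / \partial y_j > 0$, and $\omega(\theta_0, \cdot) < \pi$ for some $\theta_0$.}
Choose $n$ with $\omega < 2^n \pi$. Let $Q(z) = 4z(1-z)$ and $z = \sin^2 (2^{-n-1} \omega)$. Then
$z \in (0,1)$, $\partial z / \partial y_j > 0$, and $- \cos \omega = 2 Q^n (z) - 1$. For
$j \geq 2$ the variable $y_j$ is a Cartesian coordinate and $Q$ is a fold, so Step~1 finishes the
argument.

Let $j=1$. The polynomial $Q^n$ is an increasing diffeomorphism from $(-\infty, z_*)$ onto
$(-\infty, 1)$, where $z_* = \sin^2 (2^{-n-1} \pi)$. Choose $z_0 \in (0, z_*)$ and a short open arc
$I_0 \ni \theta_0$ over which $z \leq z_0$. Let $\chi$ be an increasing diffeomorphism of $\R$ such
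that $U = \chi \circ Q^n$ is the identity on $(-\infty, z_0]$. Then $U \geq 0$ on $[0,1]$, and the
map $x_2 \mapsto U(x_2)$ belongs to $\cS$.

Take a smooth convex closed curve $\Gamma$ in the half-plane $x_2 \leq 0$ that contains a segment
of the $x_1$-axis. Parametrize it by $\T$ so that $\Gamma(\theta)$ lies in that segment for
$\theta \notin I_0$. Let $\mathbf n (\theta)$ be the outer unit normal. We claim that
$x_2 \mapsto U(x_2)$ sends
\begin{equation*}
\Gamma(\theta) + z \, \mathbf n(\theta) \quad \text{to} \quad
\Gamma(\theta) + U(z) \, \mathbf n(\theta), \qquad z = z(\theta, y_1).
\end{equation*}
For $\theta \notin I_0$, this holds because $\mathbf n$ is vertical and $x_2 = z$. For
$\theta \in I_0$, we have $x_2 \leq z \leq z_0$, so the point is fixed and $U(z) = z$. The claim
follows.

The statement about annuli applies to $\iota$ and each of the embeddings
\begin{equation*}
(\theta, y_1) \mapsto \Gamma(\theta) + z(\theta,y_1) \, \mathbf n(\theta), \qquad
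(\theta, w) \mapsto \Gamma(\theta) + \chi \bigl( \tfrac{1+w}{2} \bigr) \, \mathbf n(\theta)
\quad (|w| \leq 1).
\end{equation*}
Between these two charts our map reads $w = - \cos \omega$. This proves Step~2.

\emph{Step 3. The map $y_1 \mapsto \zeta(\theta) y_1$, where
$\zeta(\theta) = \sin \theta \, \sin (\theta - \frac{\pi}{2d})$, is realizable on every box.}
Apply Step~2 to $\omega = \pi - \arcsin (\zeta/2) + \ve y_1$, with $\theta_0 = \pi/2$ and
$\ve > 0$ small. We have $- \cos \omega = h_0(\theta) + \frac12 \ve \zeta y_1 + O(\ve^2)$ for a
smooth function $h_0$. Use Step~1 to subtract $h_0$ and multiply by $2/\ve$, and let $\ve \to 0$.

\emph{Step 4. The map $(\theta, y_1) \mapsto (d\theta, - y_1 \sin 2d\theta)$ is realizable on every
box.} Since $d$ is a power of $2$, the Chebyshev polynomial $T_d$ is an iterate of $2x^2-1$. Hence
the map
\begin{equation*}
(x_1, x_2) \mapsto \Bigl( T_d(x_1), \;
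T_d \bigl( x_1 \cos \tfrac{\pi}{2d} + x_2 \sin \tfrac{\pi}{2d} \bigr) \Bigr)
\end{equation*}
belongs to $\cS$. It sends $(\cos\theta, \sin\theta)$ to $(\cos d\theta, \sin d\theta)$. Near
$y_1 = 0$ it therefore has the form
\begin{equation*}
(\theta, y_1) \mapsto \bigl( d\theta + O(y_1), \; \kappa(\theta) y_1 + O(y_1^2) \bigr).
\end{equation*}
Its Jacobian on the unit circle equals $d \cdot \kappa(\theta)$. Using
$T_d'(\cos\theta) = d \sin (d\theta) / \sin\theta$, we find
\begin{equation*}
\kappa(\theta) \zeta(\theta) = - \tfrac{d}{2} \sin \tfrac{\pi}{2d} \, \sin 2d\theta .
\end{equation*}
Conjugating by $y_1 \mapsto \ve y_1$ and letting $\ve \to 0$ shows that
$(\theta,y_1) \mapsto (d\theta, \kappa(\theta) y_1)$ is realizable. Precompose with the map of
Step~3 and multiply $y_1$ by a positive constant.

The map $G$ is the map of Step~4 followed by the maps
$y_j \mapsto - \cos ( \rho(\theta) (1 + \eta y_j) )$ for $1 \leq j \leq k-1$. These satisfy the
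hypotheses of Step~2 on $|y_j| \leq 3$, with $\theta_0 = 0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:torus}]
Fix $(a,b) \in \Delta$. By hypothesis (3), for large $L$ there are points $x_L \to x_0$ at which
$N_L = L^{-1} I + D\Phi(x_L)$ has characteristic polynomial $\lambda^{k-1} (\lambda - b/L)$. Take a
cyclic vector $e_k$ of $D\Phi(x_0)$, and set
\begin{equation*}
e_{k-1} = (N_L - b/L) e_k, \qquad e_{j-1} = N_L e_j \quad (2 \leq j \leq k-1).
\end{equation*}
Then $N_L e_1 = 0$, and $(e_1, \ldots, e_k)$ converges to a Jordan basis of $D\Phi(x_0)$. By
hypothesis (2), the $e_k$-component $c_L$ of $\frac12 D^2 \Phi (x_L) (e_1,e_1)$ has a nonzero
limit. Define
\begin{equation*}
\psi(X) = x_L + c_L^{-1} L^{-k} \sum_{j=1}^k L^{1-j} X_j e_j ,
\end{equation*}
and choose $\alpha$ so that $f_{\alpha,L} (x_L) = \psi (0, \ldots, 0, a)$. Since
$Df_{\alpha,L}(x_L) = L N_L$, Taylor's formula gives
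\begin{equation*}
\psi^{-1} \circ f_{\alpha,L} \circ \psi = F_{a,b} + O(1/L) \quad \text{in } C^r(D).
\end{equation*}
For large $L$, Theorem~\ref{t:main} applies to this value of $\alpha$ and to all nearby values.
\end{proof}

\end{document}
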